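\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newenvironment{pr}{\begin{proof}[\bfseries\upshape Proof]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\asA}{$(\mathscr{A})$}
\newcommand{\asD}{$(\mathscr{D})$}
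\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Dom}{Dom}

\title{\bfseries\sffamily Continuity of the integrated density of states\\ for potentials with one diffuse direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-7ex}

\begin{abstract}
\footnotesize
The integrated density of states of a stationary Schr\"odinger operator on $\R^d$ is known to be continuous for bounded potentials when $d\leq 3$ and there is no magnetic field. In higher dimension, or with a field, the available proofs need a random parameter that acts monotonically on the spectrum. We show that monotonicity is unnecessary. In every dimension, and for every smooth stationary magnetic field, continuity holds at all energies as soon as the law of the potential has no atoms along the lines parallel to a single non-zero bounded function. This function is arbitrary for $\R^d$-stationary models and summable for $\Z^d$-stationary ones. No sign, covering, density or mixing condition is imposed. The result applies to Gaussian potentials with an arbitrary continuous covariance, to correlated alloys, and to sign-changing scatterers placed on any stationary point process. The proof shows that a jump would produce Jordan chains of every length, and that these would span a neutral subspace of too large a dimension.
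\end{abstract}

\section{Introduction}

This paper studies the random Schr\"odinger operator
\begin{equation}\label{eq:H}
H=(-i\nabla-a)^2+U \qquad\text{on } L^2(\R^d),\quad d\geq 2,
\end{equation}
where the magnetic field $B=da$ and the potential $U$ are jointly stationary. The field may be zero, constant, periodic or random. The integrated density of states of $H$ is
\begin{equation}\label{eq:N}
N(E):=\E\,\tr\big(\chi_0\,\one_{(-\infty,E]}(H)\,\chi_0\big),\qquad E\in\R,
\end{equation}
where $\chi_0$ is the indicator function of the unit cube. It counts the states of energy at most $E$ per unit volume, and it jumps at $E$ exactly when $E$ is an eigenvalue of $H$ with positive probability. Jumps do occur in a magnetic field, as the Landau levels show. Whether they can occur without a field is Problem 14 in Simon's list \cite{Si00}; see also \cite[Section 1]{LMW03}. We ask how much randomness is needed to exclude them, and we show that one continuous degree of freedom, of any shape, is enough.

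Say that $U$ is \emph{diffuse along} a function $h$ if, conditionally on $B$, its law has no atoms on the lines $u+\R h$. This is the case when $U=U'+\xi h$ and the conditional law of the real random variable $\xi$, given $(B,U')$, has no atoms. Suppose that $H$ is essentially self-adjoint and that $N$ is finite. Our main theorem then gives:
\begin{itemize}
\item if $U$ is diffuse along one non-zero bounded function $h$, and if either $(B,U)$ is $\R^d$-stationary, or $(B,U)$ is $\Z^d$-stationary and $\sum_{j\in\Z^d}\|h\|_{L^\infty(j+[0,1)^d)}<\infty$, then
\end{itemize}
\[
N \text{ is continuous on } \R .
\]
The function $h$ may change sign, have zero mean, or have a very small support. A version with random directions (Theorem \ref{th:main}) also covers scatterers at random positions.

Earlier continuity results follow one of two approaches:

\smallskip
-- \textit{deterministic arguments,}

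-- \textit{spectral averaging.}
\smallskip

Deterministic arguments use no randomness. They settle the question for $d=1$ \cite{Pa80} and on the lattice \cite{CS83,DS84}. In the continuum, Bourgain and Klein \cite{BK13} proved log-H\"older continuity for bounded potentials when $d\leq3$ and $B=0$.

Spectral averaging goes back to Wegner \cite{We81}. It works in all dimensions and with magnetic fields, and it yields a modulus of continuity. However, it needs a variation of the randomness that pushes all the relevant eigenvalues in the same direction. This is the source of the sign conditions on the single-site potential in \cite{CHK07} and on the covariance in \cite{FHLM97,HLMW01b}. The extensions to models without a sign \cite{Kl95,HK02,KV06,Ve10,Ve11} restrict the energy or the shape of the potential. To our knowledge, continuity at all energies was open for general Gaussian potentials and for general sign-changing alloys, both when $d\geq 4$ and when $B\neq0$.

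Our argument moves no eigenvalue. Suppose that $N$ has a jump of size $\delta>0$ at $E$. From the translates of $h$ we build a bounded stationary function $W$, and we consider the chains
\[
(H-E)\psi_0=0,\qquad (H-E)\psi_k=W\psi_{k-1}\quad(1\leq k\leq n).
\]
Diffuseness removes the obstruction to prolonging a chain, so these chains form a space of dimension $(n+1)\delta$ per unit volume. The quadratic form of $H-E$ vanishes on their last entries. This forces $(n+1)\delta\leq N(E)$, which is false for large $n$.

Several ingredients are classical. Bounding the length of Jordan chains by a negative index is an idea from the theory of indefinite inner products \cite{Po44,GLR05}. Excluding jumps by counting dimensions is the method of \cite{DS84}, and the dimension we use is the one studied in \cite{LPV07}. The decomposition $U=U'+\xi h$ appears in \cite{FHLM97,HLMW01b}, where $h\geq 0$ and $\xi$ has a bounded conditional density. The new step is the prolongation of chains in Section \ref{sec:chains}. We do not solve Simon's problem in full: potentials with no diffuse direction, such as Bernoulli ones, are outside the scope of the theorem.

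\medskip
\noindent\textit{\bfseries Outline of the paper}

\smallskip
Section \ref{sec:back} collects the facts we need on stationary operators, dimension and unique continuation, and introduces three running examples. Section \ref{sec:chains} defines diffuse directions and constructs the chains. The continuity theorem is proved in Section \ref{sec:main} and compared with earlier results in Section \ref{sec:comp}. Measurability is checked in the Appendix.

\section{Background on stationary operators \& on their dimension theory}\label{sec:back}

\subsection{The operators and their integrated density of states}

Set $\sH:=L^2(\R^d)$, with a scalar product that is antilinear in its first argument. For $j$ in $\Z^d$, let $\chi_j$ be the indicator function of $j+[0,1)^d$. Let $\sU$ be the separable Fr\'echet space of real functions that belong to $L^p_{loc}(\R^d)$ for every finite $p$. A magnetic field is a smooth closed real $2$-form $B$. We use the Poincar\'e gauge $a=a_B$, whose $l$-th component is $\int_0^1 t\sum_k x_kB_{kl}(tx)\,dt$. For $U$ in $\sU$, we write $H=H(B,U)$ for the closure of the operator \eqref{eq:H} defined on $C_c^\infty(\R^d)$.

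Throughout the paper $(B,U)$ is random and satisfies
\[
(\mathscr{A})\quad
\begin{cases}
\text{(i) the law of $(B,U)$ is invariant under the translations of $\Z^d$,}\\
\text{(ii) $H$ is almost surely self-adjoint,}\\
\text{(iii) $N(E)<\infty$ for every real $E$.}
\end{cases}
\]

\begin{rem}\label{rem:A}
Conditions (ii) and (iii) only ensure that the problem makes sense. They hold for every $B$ when $|U|$ is bounded by a constant, by \cite{LS81} and the diamagnetic inequality. They also hold when $B$ is constant, $U$ is ergodic and $\E\int\chi_0|U|^p<\infty$ for some $p>d+1$; see \cite[Section 2 and Theorem 3.1]{HLMW01a}. In the latter case that theorem also identifies $N$, at its points of continuity, with the limit of the finite-volume eigenvalue counting functions.
\end{rem}

\subsection{Covariant subspaces and their dimension}

Let $W$ be a random real function with $|W|\leq1$, and suppose that the law of $\omega:=(B,U,W)$ is invariant under the shifts $\theta_j\omega:=\omega(\cdot-j)$, $j\in\Z^d$. The vector field $a_{B(\cdot-j)}-a_B(\cdot-j)$ is the gradient of a smooth real function $\lambda_{j,B}$. The unitary operator $S_{j,\omega}f:=e^{i\lambda_{j,B}}f(\cdot-j)$ transforms $H_\omega$ into $H_{\theta_j\omega}$, $W$ into $W(\cdot-j)$, and $\chi_m$ into $\chi_{m+j}$. These operators act componentwise on powers of $\sH$.

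A weakly measurable family of bounded operators $T_\omega:\sH^{m}\to\sH^{m'}$ is \emph{covariant} if, for every $j$, one has $T_{\theta_j\omega}=S_{j,\omega}T_\omega S_{j,\omega}^*$ almost surely. A random closed subspace $\cK$ is covariant if its orthogonal projection $P_\cK$ is. Its dimension per unit volume is
\[
\dim\cK:=\E\,\tr(\chi_0P_\cK\chi_0)=\E\,\|P_\cK\chi_0\|_{HS}^2\in[0,\infty].
\]
In particular, for a Borel set $I$, the dimension of $\ran\one_I(H)$ is the mass of $I$ for the Stieltjes measure $dN$. The next lemma is standard (see \cite{LPV07}); we include its short proof.

\begin{lem}\label{lem:dim}
Let $\cK$, $\cK'$ and $T$ be covariant.
\begin{enumerate}[label=(\roman*)]
\item $\dim\cK=0$ if and only if $\cK=\{0\}$ almost surely.
\item If $\cK\subset\cK'$, then $\dim\cK\leq\dim\cK'$. If moreover the two dimensions are equal and finite, then $\cK=\cK'$ almost surely.
\item $\dim\cK=\dim(\cK\cap\ker T)+\dim\overline{T\cK}$.
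\end{enumerate}
\end{lem}

\begin{pr}
By covariance, $\E\|P_\cK\chi_j\|_{HS}^2=\dim\cK$ for every $j$, which gives (i). The dimension is additive over orthogonal sums, and (ii) follows. For (iii), let $J$ be the partial isometry in the polar decomposition of $TP_\cK$. It is covariant, its initial space is $\cK\ominus(\cK\cap\ker T)$, and its final space is $\overline{T\cK}$. These two spaces have the same dimension, since
\[
\E\|J\chi_0\|_{HS}^2=\sum_j\E\|\chi_jJ\chi_0\|_{HS}^2=\sum_j\E\|\chi_0J\chi_{-j}\|_{HS}^2=\E\|J^*\chi_0\|_{HS}^2 .\qedhere
\]
\end{pr}

\subsection{Unique continuation}

We need unique continuation only in the following qualitative form. See \cite{Re01}, and also \cite{dFG92} for the passage from sets of positive measure to zeros of infinite order.

\begin{theo}\label{th:ucp}
Let $v\in H^2_{loc}(\R^d)$ satisfy $|\Delta v|\leq A_0|v|+A_1|\nabla v|$ almost everywhere, where $A_0\in\sU$ and $A_1$ is locally bounded. If $v$ vanishes on a set of positive Lebesgue measure, then $v=0$.
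\end{theo}

\begin{lem}\label{lem:ucp}
Let $W$ be a non-zero element of $L^\infty(\R^d)$. Let $v\in\Dom(H)$ and $v'\in\sH$ satisfy $(H-E)v=Wv'$ and $Wv=0$. Then $v=0$.
\end{lem}

\begin{pr}
In the sense of distributions, $(-i\nabla-a)^2v=(E-U)v+Wv'$. The right-hand side lies in $L^q_{loc}$ for every $q<2$, so interior elliptic regularity gives $v\in W^{2,q}_{loc}$ for $1<q<2$. By Sobolev's embedding, $v\in L^r_{loc}$ for some $r>2$. Hence $Uv\in L^2_{loc}$ and $v\in H^2_{loc}$.

The function $v$ vanishes almost everywhere on the set $Z:=\{W\neq0\}$, which has positive measure. So do its first and second derivatives \cite[Lemma 7.7]{GT01}. Thus $(H-E)v=0$ almost everywhere on $Z$. Outside $Z$ one has $(H-E)v=Wv'=0$. Therefore $(H-E)v=0$, and Theorem \ref{th:ucp} applies.
\end{pr}

\subsection*{Three families of potentials}

The following models will serve as running examples. In each of them, $V$ is a random background potential with values in $\sU$.

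\begin{ex}\label{ex:ref}
\textbf{1.} (Gaussian potentials.) Here $U=V+X$, where $(B,V)$ is $\Z^d$-stationary and $X$ is independent of $(B,V)$. The field $X$ is measurable, centered, Gaussian and $\R^d$-stationary. Its covariance $C(x):=\E[X(x)X(0)]$ is any continuous covariance with $C(0)>0$.

\textbf{2.} (Correlated alloys.) Here $U=V+\sum_{j\in\Z^d}\xi_j\,u(\cdot-j)$, where $u$ is real, non-zero and satisfies $\sum_j\|\chi_ju\|_\infty<\infty$. The couplings $\xi_j$ are bounded by a constant and $(B,V,\xi)$ is $\Z^d$-stationary. The conditional law of $\xi_0$ given $(B,V,(\xi_j)_{j\neq0})$ has almost surely no atoms.

\textbf{3.} (Scatterers with random charges.) Here $U=V+\sum_{x\in\Xi}\xi_x\,u(\cdot-x)$, where $u$ is real, non-zero, bounded and compactly supported. The set $\Xi$ is a locally finite, almost surely non-empty random subset of $\R^d$, and $(B,V,\Xi)$ is $\Z^d$-stationary. Given $(B,V,\Xi)$, the charges $\xi_x$ are independent with a fixed law $\mu$ that is not purely atomic. One may take for $\Xi$ the lattice, a perturbed lattice or a Poisson process.
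\end{ex}

\section{Jordan chains along diffuse directions}\label{sec:chains}

We first state the assumption on the randomness and verify it for the running examples. We then introduce the chains and show that they can be prolonged.

\subsection{Diffuse directions}

Let $Y$ be a random element of a standard Borel space. We think of $Y$ as the part of the randomness that is kept fixed. Let $h=h(Y)$ be a bounded real function on $\R^d$ which, as an element of $\sU$, depends measurably on $Y$.

\begin{defi}\label{def:diffuse}
The potential $U$ is \emph{diffuse along $h$ given $Y$} if $\Pb\big((Y,U)\in\Gamma\big)=0$ for every Borel set $\Gamma$ with the following property: for all $(y,u)$, the set $\{t\in\R:\ (y,u+t\,h(y))\in\Gamma\}$ is at most countable.
\end{defi}

\begin{rem}\label{rem:diffuse}
\textbf{1.} Suppose that $U=U'+\xi h$ and that, on the event $\{h\neq0\}$, the conditional law of $\xi$ given $(Y,U')$ has almost surely no atoms. Then $U$ is diffuse along $h$ given $Y$. Indeed, a set $\Gamma$ as above contains no point with $h(y)=0$, and on $\{h\neq 0\}$ the event $\{(Y,U)\in\Gamma\}$ confines $\xi$ to a countable set determined by $(Y,U')$.

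\textbf{2.} The property depends only on the law of $(Y,U)$. By Fubini's theorem, it is preserved if one adds to $Y$ a random element independent of $(Y,U)$.
\end{rem}

Our assumption is that, possibly on an enlarged probability space, there is a random element $Y$ which determines $B$, a real function $W$ and a sequence $(h_m)$ of bounded real functions, such that
\[
(\mathscr{D})\quad
\begin{cases}
\text{(i) $(B,U,W)$ is $\Z^d$-stationary, $|W|\leq1$, and $W\neq0$ in $L^\infty(\R^d)$ almost surely,}\\
\text{(ii) $U$ is diffuse along each $h_m$ given $Y$,}\\
\text{(iii) almost surely, every $g\in L^1(\R^d)$ with $\int gh_m=0$ for all $m$ satisfies $\int gW=0$.}
\end{cases}
\]
Condition (iii) says that $W$ lies in the weak$^*$ closed span of the $h_m$. We do not assume that $U$ is diffuse along $W$ itself, and in general it is not. The next proposition shows that a single direction suffices to produce $W$.

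\begin{prop}\label{prop:suff}
Let $h$ be a non-zero, bounded, real and non-random function. Assumption \asD{} holds in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item $U$ is diffuse along $h$ given $B$, and $M:=\sum_j\|\chi_jh\|_\infty<\infty$.
\item $U$ is diffuse along $h(\cdot-y)$ given $B$, for every $y$ in $\Q^d$.
\item $U$ is diffuse along $h$ given $B$, and $(B,U)$ is $\R^d$-stationary.
\end{enumerate}
\end{prop}

\begin{pr}
(a) By stationarity, $U$ is diffuse along every $h_j:=h(\cdot-j)$, $j\in\Z^d$. Let $(c_j)$ be independent uniform variables on $[0,1]$, independent of $(B,U)$. Set $Y:=(B,(c_j))$ and $W:=M^{-1}\sum_jc_jh_j$. Then $(B,U,W)$ is stationary and $|W|\leq1$. Given the other $c_j$, at most one value of $c_0$ makes $W$ vanish, so (i) holds. Condition (ii) follows from Remark \ref{rem:diffuse}, and (iii) from dominated convergence.

(b) The Fourier transform of $h$ is a non-zero tempered distribution, and its support is symmetric because $h$ is real. Choose a point $k$ in this support. Let $\vartheta$ be uniform on $[0,2\pi)$ and independent of $(B,U)$, and set
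\[
Y:=(B,\vartheta),\qquad W(x):=\cos(k\cdot x+\vartheta).
\]
Conditions (i) and (ii) hold for the countable family $h(\cdot-y)$, $y\in\Q^d$. Let $g\in L^1$ annihilate this family. Translations are continuous in $L^1$, so $g$ annihilates all translates of $h$, that is, $g(-\,\cdot)*h=0$. Now, if $f\in L^1$, $h\in L^\infty$ and $f*h=0$, then $\widehat f$ vanishes on the support of $\widehat h$ (Wiener's theorem, \cite[Theorem 9.3]{Ru91}). Hence $\int g(x)e^{\pm ik\cdot x}dx=0$, and (iii) follows.

(c) By stationarity, this is a special case of (b).
\end{pr}

\begin{prop}\label{prop:ref}
The three potentials of Example \ref{ex:ref} satisfy \asD.
\end{prop}

\begin{pr}
\textbf{1.} For $y$ in $\R^d$, write $X=X_y+\xi_y\,C(\cdot-y)$ with $\xi_y:=X(y)/C(0)$. The Gaussian field $X_y$ is uncorrelated with $\xi_y$. So $\xi_y$ is a non-degenerate Gaussian variable independent of $(B,V+X_y)$. By Remark \ref{rem:diffuse}, case (b) of Proposition \ref{prop:suff} applies with $h=C$.

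\textbf{2.} By Remark \ref{rem:diffuse}, case (a) applies with $h=u$.

\textbf{3.} Put $\varepsilon_x:=1$ if $\xi_x$ is not an atom of $\mu$, and $\varepsilon_x:=0$ otherwise. A non-empty stationary set is almost surely infinite, so some $\varepsilon_x$ equals $1$. Attach to the points of $\Xi$ further independent marks $c_x$, uniform on $[0,1]$. Let $u$ be supported in the closed ball of radius $r$ centered at $0$, and let $n_x$ be the number of points of $\Xi$ at distance at most $2r$ from $x$. Set
\[
Y:=\big(B,V,\Xi,(\varepsilon_x),(c_x)\big),\qquad h_x:=\varepsilon_x\,u(\cdot-x),\qquad W:=\frac1{\|u\|_\infty}\sum_{x\in\Xi}\frac{c_x}{n_x}\,h_x ,
\]
and enumerate $\Xi$ measurably. If $n$ points of $\Xi$ lie at distance at most $r$ from a given point, each of them has $n_x\geq n$. Hence $W$ and all its partial sums are bounded by $1$. Conditions (i) and (iii) now follow as in the proof of Proposition \ref{prop:suff}(a). Given $Y$, the charges are independent, and the law of $\xi_x$ has no atoms when $\varepsilon_x=1$. Remark \ref{rem:diffuse} then gives (ii).
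\end{pr}

\subsection{Chains and their orthogonality relations}

From now on we assume \asA{} and \asD, we fix a real $E$, and we write $L:=H-E$.

\begin{defi}[Chains]
For $n\geq0$, let $\cC_n$ be the space of all $\psi=(\psi_0,\dots,\psi_n)$ in $\Dom(H)^{n+1}$ such that
\begin{equation}\label{eq:chain}
L\psi_0=0,\qquad L\psi_k=W\psi_{k-1}\quad(1\leq k\leq n).
\end{equation}
\end{defi}

These are the Jordan chains, at $s=0$, of the pencil $L-sW$. It will be important that $\cC_n$ is the kernel of a self-adjoint operator. Let $\bL_n$ be the operator on $\sH^{n+1}$, with domain $\Dom(H)^{n+1}$, whose matrix entries are
\begin{equation}\label{eq:Ln}
(\bL_n)_{kl}:=\one_{\{k+l=n\}}\,L-\one_{\{k+l=n-1\}}\,W,\qquad 0\leq k,l\leq n.
\end{equation}
It is self-adjoint, as a bounded symmetric perturbation of the tensor product of $L$ with a symmetric permutation matrix. Its kernel is $\cC_n$, which is therefore closed and covariant. Adding $th$ to $U$, with $h$ bounded and $W$ unchanged, adds $tD_h$ to $\bL_n$, where
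\[
(D_h)_{kl}:=\one_{\{k+l=n\}}\,h .
\]

The next lemma is a form of the familiar fact that a separable Hilbert space contains no uncountable orthonormal family.

\begin{lem}\label{lem:count}
Let $A$ be self-adjoint and $D$ be bounded and self-adjoint on a separable Hilbert space. Let $P_t$ be the orthogonal projection onto $\ker(A+tD)$. Then $P_tDP_t=0$ for all but countably many real $t$.
\end{lem}

\begin{pr}
For $\eta>0$, let $I_\eta$ be the set of those $t$ for which some unit vector $f_t\in\ker(A+tD)$ satisfies $|\langle f_t,Df_t\rangle|>\eta$. If $s\neq t$ belong to $I_\eta$, then
\[
-s\,\langle f_s,Df_t\rangle=\langle Af_s,f_t\rangle=\langle f_s,Af_t\rangle=-t\,\langle f_s,Df_t\rangle ,
\]
so $\langle f_s,Df_t\rangle=0$. It follows that $\eta<|\langle f_t-f_s,Df_t\rangle|\leq\|D\|\,\|f_t-f_s\|$. By separability, $I_\eta$ is at most countable. Finally, if the self-adjoint operator $P_tDP_t$ is non-zero, then $t\in I_{1/q}$ for some integer $q\geq1$.
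\end{pr}

\begin{prop}\label{prop:orth}
Almost surely, for every $n\geq0$ and all $\phi,\psi$ in $\cC_n$,
\begin{equation}\label{eq:orth}
\langle\phi_k,W\psi_l\rangle=0\qquad\text{whenever } k+l=n .
\end{equation}
\end{prop}

\begin{pr}
Fix $n$ and $m$. For a value $y$ of $Y$ and a potential $u$ such that $H(B(y),u)$ is self-adjoint, let $P(y,u)$ be the projection onto the kernel of the operator \eqref{eq:Ln} built from $B(y)$, $u$ and $W(y)$. Let $\Gamma$ be the set of such pairs for which
\[
P(y,u)\,D_{h_m(y)}\,P(y,u)\neq0 .
\]
This set is Borel (see the Appendix). Along a line $t\mapsto u+t\,h_m(y)$, the Schr\"odinger operator is self-adjoint either for all $t$ or for none. Lemma \ref{lem:count} then shows that $(y,u+t\,h_m(y))\in\Gamma$ for at most countably many $t$. By \asD(ii), $(Y,U)\notin\Gamma$ almost surely.

Hence, almost surely, for all $n$ and all $\phi,\psi$ in $\cC_n$, the integrable function $g:=\sum_{k+l=n}\overline{\phi_k}\,\psi_l$ satisfies
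\[
\int g\,h_m=\langle\phi,D_{h_m}\psi\rangle=0\qquad\text{for every } m .
\]
By \asD(iii), $\int gW=0$, that is,
\begin{equation}\label{eq:sum}
\sum_{k+l=n}\langle\phi_k,W\psi_l\rangle=0 .
\end{equation}
The $n+1$ terms of this sum are equal. Indeed, if $k+l=n$ and $k\geq1$, then \eqref{eq:chain} gives
\[
\langle\phi_k,W\psi_l\rangle=\langle\phi_k,L\psi_{l+1}\rangle=\langle L\phi_k,\psi_{l+1}\rangle=\langle\phi_{k-1},W\psi_{l+1}\rangle .
\]
So each term of \eqref{eq:sum} vanishes.
\end{pr}

\subsection{Prolongation of chains}

Let
\[
\delta:=\dim\ker L=N(E)-N(E-),
\]
which is finite by \asA. Let $\pi_n:\cC_{n+1}\to\cC_n$ be the map that deletes the last entry of a chain.

\begin{theo}\label{th:prolong}
For every $n\geq0$, one has $\dim\cC_n=(n+1)\delta$, and $\pi_n$ has dense range almost surely.
\end{theo}

\begin{pr}
We argue by induction, starting from $\dim\cC_0=\delta$. Suppose that $\dim\cC_n=(n+1)\delta$ and that $\pi_0,\dots,\pi_{n-1}$ have dense range. Then the first entries $\phi_0$ of the chains $\phi\in\cC_n$ are dense in $\ker L$. Taking $k=0$ in \eqref{eq:orth}, we obtain
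\begin{equation}\label{eq:perp}
W\psi_n\perp\ker L\qquad\text{for every }\psi\in\cC_n .
\end{equation}

The range of $L$ need not be closed, so \eqref{eq:perp} does not yet solve the equation $L\psi_{n+1}=W\psi_n$. For $\eta>0$, let $\Pi_\eta$ be the spectral projection of $L$ on $(-\eta,\eta)\setminus\{0\}$, and set
\[
\cC_n^\eta:=\{\psi\in\cC_n:\ \Pi_\eta W\psi_n=0\}.
\]
Lemma \ref{lem:dim}, applied to $T\psi:=\Pi_\eta W\psi_n$, gives
\[
\dim\cC_n^\eta\geq(n+1)\delta-\dim\ran\Pi_\eta .
\]
The measure $dN$ is locally finite, so $\dim\ran\Pi_\eta\to0$ as $\eta\to0$.

Let $\psi\in\cC_n^\eta$. By \eqref{eq:perp}, the vector $W\psi_n$ lies in the spectral subspace of $L$ associated with $\R\setminus(-\eta,\eta)$. Hence $W\psi_n=L\psi_{n+1}$ for some $\psi_{n+1}$ in $\Dom(H)$, and $\psi$ belongs to the range of $\pi_n$. The closure of this range is thus a covariant subspace of $\cC_n$ which contains every $\cC_n^\eta$. It has dimension $(n+1)\delta$, and by Lemma \ref{lem:dim}(ii) it equals $\cC_n$ almost surely.

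Finally, the kernel of $\pi_n$ consists of the chains $(0,\dots,0,f)$ with $f\in\ker L$, so it has dimension $\delta$. Lemma \ref{lem:dim}(iii) gives $\dim\cC_{n+1}=\delta+(n+1)\delta$, which completes the induction.
\end{pr}

\section{Continuity of the integrated density of states}\label{sec:main}

\subsection{The main theorem}

\begin{theo}\label{th:main}
Under Assumptions \asA{} and \asD, the function $N$ is continuous on $\R$. Equivalently, every fixed real number is almost surely not an eigenvalue of $H$.
\end{theo}

\begin{pr}
The two statements are equivalent by Lemma \ref{lem:dim}(i). Fix $E$ and $n\geq1$, and keep the notation of Section \ref{sec:chains}. We have to show that $\delta=0$.

\smallskip
\textbf{First step:} \emph{almost surely, $\langle\psi_n,L\psi_n\rangle=0$ for every $\psi$ in $\cC_n$.}

On $\cC_n$ this quantity equals $\langle\psi_n,W\psi_{n-1}\rangle$, which is continuous for the norm of $\sH^{n+1}$. By Proposition \ref{prop:orth}, applied to $\cC_{2n-1}$ with $k=n$ and $l=n-1$, it vanishes whenever $\psi$ is the beginning of a chain in $\cC_{2n-1}$. Such $\psi$ are dense in $\cC_n$ by Theorem \ref{th:prolong}.

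\smallskip
\textbf{Second step:} \emph{almost surely, a chain $\psi\in\cC_n$ with $\psi_n=0$ is zero.}

Suppose that $\psi_k=0$ for some $k\geq1$. Then $W\psi_{k-1}=L\psi_k=0$. Moreover $L\psi_{k-1}=W\psi_{k-2}$, with the convention $\psi_{-1}:=0$. Lemma \ref{lem:ucp} gives $\psi_{k-1}=0$, and we conclude by descending induction.

\smallskip
\textbf{Third step:} \emph{$\dim\cC_n\leq N(E)$.}

Consider the covariant operator $T\psi:=\one_{(-\infty,E]}(H)\,\psi_n$. If $\psi\in\cC_n$ and $T\psi=0$, then the spectral measure of $\psi_n$ for $L$ is carried by $(0,\infty)$. By the first step, its first moment is zero. Hence $\psi_n=0$, and $\psi=0$ by the second step. So $T$ is injective on $\cC_n$, and Lemma \ref{lem:dim} gives
\[
\dim\cC_n=\dim\overline{T\cC_n}\leq\dim\ran\one_{(-\infty,E]}(H)=N(E).
\]

Together with Theorem \ref{th:prolong}, this shows that $(n+1)\delta\leq N(E)<\infty$ for every $n$. Therefore $\delta=0$.
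\end{pr}

Propositions \ref{prop:suff} and \ref{prop:ref} now yield the result announced in the introduction and its applications.

\begin{coro}\label{cor:one}
Assume \asA, and let $U$ be diffuse, given $B$, along a non-zero, bounded, real and non-random function $h$. If $(B,U)$ is $\R^d$-stationary, or if $\sum_j\|\chi_jh\|_\infty<\infty$, then $N$ is continuous.
\end{coro}

\begin{coro}\label{cor:ref}
For each of the three potentials of Example \ref{ex:ref}, Assumption \asA{} implies that $N$ is continuous.
\end{coro}

By Remark \ref{rem:A}, Corollary \ref{cor:ref} covers every ergodic Gaussian potential with continuous, non-zero covariance, in every dimension and every constant magnetic field. It also covers the second and third examples in any smooth stationary field when the potential is bounded.

\subsection{On the hypotheses and the conclusion}

\begin{rem}
\textbf{1.} Some hypothesis such as diffuseness is needed, and no modulus of continuity follows from it. Take $d=2$, a constant field $b>0$, and a constant potential $U\equiv\xi$, where $\xi$ is a bounded random variable. Then
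\[
N(E)=\frac b{2\pi}\sum_{\ell\geq0}\Pb\big(\xi\leq E-(2\ell+1)b\big).
\]
This function is continuous exactly when $\xi$ has no atoms, that is, when $U$ is diffuse along $h=1$. It is no more regular than the distribution function of $\xi$.

\textbf{2.} The direction $h$ has to be a function. With point impurities on a lattice and a strong enough field, Landau levels remain infinitely degenerate for all values of the couplings \cite{DMP99}. What fails in that model is the second step of the proof.

\textbf{3.} In cases (b) and (c) of Proposition \ref{prop:suff}, and so for Gaussian potentials, $W$ vanishes only on a null set. The second step is then immediate, and unique continuation is not used.
\end{rem}

\section{Comparison with other continuity results}\label{sec:comp}

\subsection{Comparison with deterministic results}

For bounded $U$, $B=0$ and $d\leq3$, the theorem of Bourgain and Klein \cite{BK13} is stronger than ours: it needs no randomness and gives a modulus of continuity. It rests on quantitative unique continuation, whose exponents impose the restriction on $d$. No such deterministic statement can hold in a constant magnetic field. Theorem \ref{th:main} has no restriction on the dimension or on the field. Since the background $(B,V)$ in Example \ref{ex:ref} is arbitrary, it also shows that jumps are unstable. Whatever jumps a stationary operator may have, they all disappear when one adds an arbitrarily weak perturbation of one of the three types.

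\subsection{Comparison with spectral averaging}

When spectral averaging applies, it gives H\"older or Lipschitz continuity under suitable regularity of the couplings. The comparison below is therefore about the class of models.

\medskip
\noindent\textit{\bfseries Alloy-type potentials}

\smallskip
Combes, Hislop and Klopp \cite{CHK07} obtain continuity at all energies for non-negative single-site potentials $u$. For sign-changing $u$, the estimates of \cite{Kl95,HK02} concern low energies, or gaps of the unperturbed operator at weak disorder. Those of \cite{KV06,Ve10} require $u$ to be a generalized step function. The Wegner estimate of \cite{LPTV15} grows faster than the volume, so it does not imply that $N$ is continuous. In Corollary \ref{cor:ref} the shape of $u$, the energy and the strength of the disorder are arbitrary, and the couplings may be dependent and singular continuous.

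\medskip
\noindent\textit{\bfseries Gaussian potentials}

\smallskip
The Lipschitz estimates of \cite{FHLM97,HLMW01b} assume that $C*\nu$ is non-negative and non-zero for some finite signed measure $\nu$. Veseli\'c \cite{Ve11} verified this condition for compactly supported covariances of positive mean. It cannot be met when the spectral measure of $X$ vanishes near the origin, because the Fourier transform of a non-zero, bounded, non-negative function always has the origin in its support. Monochromatic random waves are the basic example. Corollary \ref{cor:ref} applies to them.

These waves also show why chains of length greater than one are needed. Take $d=2$, a constant field and $C(x)=J_0(\kappa|x|)$. Let $P_\ell$ be the projection onto the $\ell$-th Landau level, with $\ell\geq1$. For suitable values of $\kappa$ one has $P_\ell XP_\ell=0$ almost surely \cite[Example 1]{HLW01}. The level is then not broadened at first order, and the integrated density of states of the single-band approximation keeps its jump. By Corollary \ref{cor:ref}, the full operator has no jump, however small the coupling in front of $X$.

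\appendix
\section*{Appendix: Measurability}

Give the magnetic fields the $C^\infty_{loc}$ topology, and give $U$ and $W$ the topology of $\sU$. For $f$ in $C_c^\infty(\R^d)$, the map $(B,U)\mapsto H(B,U)f$ is continuous with values in $\sH$. Choose a countable subset $F$ of $C_c^\infty(\R^d)$ such that every test function is a $C^2$ limit of elements of $F$ supported in a common compact set. Then $H(B,U)$ is self-adjoint if and only if both sets $(H\pm i)F$ are dense in $\sH$. This is a Borel condition, and it is unaffected by adding a bounded real function to $U$.

On the set where this condition holds and $|W|\leq 1$, test functions form a common core for the operators $H$, and likewise for the operators $\bL_n$. Both therefore depend continuously on $(B,U,W)$ in the strong resolvent sense \cite[Theorem VIII.25]{RS80}. By a monotone class argument, their bounded Borel functions are weakly Borel in $(B,U,W)$. This includes the projections onto their kernels.

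Multiplication by a bounded function is weakly Borel in that function. Since $\sH$ is separable, weak measurability is preserved by sums, products, adjoints, bounded Borel functions of self-adjoint elements, and strong limits. The partial isometry in the polar decomposition of a bounded operator $T$ is the strong limit of $T(T^*T+\eta)^{-1/2}$ as $\eta\downarrow0$. All the operators and subspaces used in the paper are obtained by these operations, so they are measurable, and the set $\Gamma$ in the proof of Proposition \ref{prop:orth} is Borel. The same operations commute with unitary conjugation. Hence every object built from $H$ and $W$ alone is covariant.

\end{document}
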